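\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.3in]{geometry}

\title{Midpoints of sets with no three points on a line}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newcommand*{\Z}{\mathbb{Z}}
\newcommand*{\R}{\mathbb{R}}
\newcommand*{\F}{\mathbb{F}}
\newcommand*{\E}{\mathbb{E}}
\newcommand*{\HH}{\mathbf{H}}
\newcommand*{\dd}{\mathrm{d}}
\newcommand*{\abs}[1]{\lvert #1\rvert}
\DeclareMathOperator{\tv}{TV}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{claim}{Claim}

\begin{document}
\maketitle
\begin{abstract}
We prove that $n$ points in the plane, no three of them collinear, determine
at least $n2^{c\sqrt{\log n}}$ distinct midpoints and at least as many distinct
differences, for all large $n$. This matches the known constructions up to
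the value of $c>0$. More generally, we find the least doubling of a set with
at most $t$ points on a line, up to a constant factor in the exponent.
\end{abstract}

\section*{Introduction}
The midpoints of a set $A\subset\R^2$ are the points $(a+b)/2$ with $a,b$
distinct elements of $A$. Let $\mu(n)$ be the least number of midpoints of an
$n$-point set with no three points on a line. Up to an error of at most $n$,
this is the least size of the sumset $A+A=\{a+b:a,b\in A\}$ of such a set.

Erd\H{o}s, Fishburn and F\"uredi~\cite{EFF} conjectured that
$\mu(n)/n\to\infty$. Pach~\cite{Pach} deduced this from Freiman's theorem,
and showed that
\begin{equation}\label{upper}
\mu(n)\leq n2^{C\sqrt{\log n}}.
\end{equation}
Here and below logarithms are to the base $2$. Constructions of the same
strength were given by Stanchescu~\cite{Stan} and Matou\v{s}ek~\cite{Mat}, and,
for the number of differences, earlier by Erd\H{o}s, F\"uredi, Pach and
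Ruzsa~\cite{EFPR}. Lower bounds of the form $n(\log n)^c$ are due to
Stanchescu~\cite{Stan}, Sanders~\cite{San09}, and P\'or and Wood~\cite{PW}.

Pach's argument improves with the bounds in Freiman's theorem. The best
of these is due to Raghavan~\cite{Rag}: a set with $\abs{A+A}\leq K\abs{A}$ is
covered by $2^f$ translates of a convex progression of dimension at most $f$
and size at most $2^f\abs{A}$, where $f=O(\log K\log\log K)$ for large $K$.
It leads to $\mu(n)\geq n2^{\sqrt{\log n}/(\log\log n)^{O(1)}}$. The bound
$f=O(\log K)$ would close the gap, but that is the polynomial Freiman--Ruzsa
conjecture over the integers, which is open. We show unconditionally that
\eqref{upper} is sharp.

\begin{theorem}\label{mainthm}
There is an absolute constant $c>0$ with the following property. If
$A\subset\R^d$ is a set of $n\geq 2$ points, no three of them collinear, then
\begin{equation*}
\abs{A+B}\geq n2^{c\sqrt{\log n}}
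\end{equation*}
for every $n$-element set $B\subset\R^d$. Consequently
$\mu(n)=n2^{\Theta(\sqrt{\log n})}$ as $n\to\infty$.
\end{theorem}
The choice $B=-A$ shows that the construction in~\cite{EFPR} is optimal in the
same sense.

P\'or and Wood~\cite{PW} also considered sets in which longer collinear
subsets are allowed. For these we obtain the order of the exponent in the
whole range. Let $\sigma(n,t)$ be the minimum of $\abs{A+A}/n$ over all
$n$-point sets $A\subset\R^2$ having at most $t$ points on every line.
\begin{theorem}\label{generalthm}
Uniformly in $2\leq t\leq n$,
\begin{equation*}
\log\sigma(n,t)=\Theta\left(\min\Bigl(\sqrt{\log n},\
\frac{\log n}{\log t}\Bigr)\right).
\end{equation*}
\end{theorem}

A set without collinear triples has no three-term arithmetic progression, but
the known bounds in Roth's theorem are too weak to give
theorem~\ref{mainthm}. We use instead that every three terms of a long
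progression are collinear. The progression is supplied by the next result.
\begin{theorem}\label{apthm}
There are absolute constants $c,C>0$ with the following property. If $K\geq 2$
and $A\subset\Z$ is a finite non-empty set with $\abs{A-A}\leq K\abs{A}$, then
there is an arithmetic progression $P\subset\Z$ such that
\begin{equation*}
\abs{P}\geq\abs{A}^{c/\log K}\qquad\text{and}\qquad
\abs{A\cap P}\geq K^{-C}\abs{P}.
\end{equation*}
\end{theorem}
The one deep ingredient in the proof is the theorem of Gowers, Green, Manners
and Tao~\cite{GGMT} on small doubling in $\F_2^r$. We make no attempt to
optimize the constants. Here are two further consequences; for the history
of the problem on squares see Chang~\cite{Chang}.
\begin{corollary}\label{cor}
As $n\to\infty$, the largest number of parallelograms spanned by $n$ points
in the plane with no three on a line is $n^32^{-\Theta(\sqrt{\log n})}$.
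Every set $A$ of $n\geq 2$ perfect squares satisfies
$\abs{A+A}\geq n2^{c\sqrt{\log n}}$ with an absolute constant $c>0$.
\end{corollary}

There are four sections. The first collects entropy inequalities. In the
second we show that a set of small doubling acquires many almost periods after
a mild smoothing. The third concerns small doubling in groups with much
$2$-torsion. In the fourth we use the almost periods to lift a set of integers
to such a group, and prove the results above.

\section{Notation and tools}
All random variables take finitely many values. The Shannon entropy of $X$ is
$\HH(X)$. The symbol $X'$ stands for an independent copy of $X$, and $2X$
means $X+X$. For a finite group $V$, the variable $U_V$ is uniform on $V$ and
independent of everything else. The Ruzsa distance between variables with
values in an abelian group is
\begin{equation*}
\dd[X;Y]=\HH(X-Y')-\tfrac12\HH(X)-\tfrac12\HH(Y),
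\end{equation*}
where $Y'$ is independent of $X$. It is non-negative, symmetric, unchanged by
translation of either variable, and obeys the triangle inequality. For
independent $X,Y,Z$ we have $\HH(X+Y)\geq\HH(X)$, as well as the
Kaimanovich--Vershik inequality
\begin{equation}\label{KV}
\HH(X+Y+Z)-\HH(X+Y)\leq\HH(X+Z)-\HH(X).
\end{equation}
These facts can be found in \cite[Appendix~A]{GGMT}.

\begin{theorem}[\cite{GGMT}, Theorem~1.8]\label{pfr}
For any $\F_2^r$-valued variables $X,Y$ there is a subgroup $V$ of $\F_2^r$
with $\dd[X;U_V]+\dd[Y;U_V]\leq 11\,\dd[X;Y]$.
\end{theorem}

Suppose $X$ takes values in an abelian group $G$, and $V$ is a finite
subgroup of $G$. Let $\pi_V\colon G\to G/V$ be the quotient map. The
\emph{fibers} of $X$ are the conditioned variables $X_y=(X\mid\pi_VX=y)$. Put
$\dd_V(X)=\E\,\dd[X_y;X_{y'}]$, where $y,y'$ are independent samples of
$\pi_VX$.
\begin{lemma}[Fibring lemma, \cite{GMT}, Proposition~1.4]\label{fibring}
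We have
\begin{equation*}
\dd[\pi_VX;\pi_VX]+\dd_V(X)\leq\dd[X;X].
\end{equation*}
\end{lemma}

A set of small doubling has small sums of dilates~\cite{Bukh}. We need the
simplest entropy form of this fact. It is a variant of an inequality of
Green, Manners and Tao~\cite{GMT}.
\begin{lemma}\label{dilate}
In every abelian group, $\HH(X'-2X)\leq\HH(X)+3\,\dd[X;X]$.
\end{lemma}
\begin{proof}
Let $X_1,X_2,X_3$ be independent copies of $X$. Each of
$P=(X_1-X_2-X_3,\,X_3-X_2)$ and $Q=(X_1,X_2)$ determines $X_1-2X_2$, and
together they determine $X_1,X_2,X_3$. By submodularity of entropy,
\begin{equation*}
\HH(X_1-2X_2)\leq\HH(P)+\HH(Q)-\HH(P,Q)=\HH(P)-\HH(X).
\end{equation*}
The second coordinate of $P$ has entropy $\HH(X)+\dd[X;X]$. By \eqref{KV} the
first has entropy at most $\HH(X)+2\,\dd[X;X]$.
\end{proof}

The total variation distance is
$\tv(X,Y)=\frac12\sum_x\abs{\Pr(X=x)-\Pr(Y=x)}$.
\begin{definition}
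An integer $v$ is an \emph{$\epsilon$-period} of an integer-valued variable
$Y$ if $\tv(Y,Y+v)\leq\epsilon$.
\end{definition}
If $v$ is an $\epsilon$-period, then so is $-v$.
\begin{lemma}\label{carry}
Let $v_1,\dotsc,v_N$ be $\epsilon$-periods of $Y$. If $Y,Z,c_1,\dotsc,c_N$ are
independent integer-valued variables with $c_i\in\{0,1\}$, then
\begin{equation*}
\HH(Y+Z+c_1v_1+\dotsb+c_Nv_N)\leq\HH(Y+Z)+\epsilon N.
\end{equation*}
\end{lemma}
\begin{proof}
By \eqref{KV} it suffices to show that $\HH(Y+c_iv_i)-\HH(Y)\leq\epsilon$.
This difference is the mutual information between $c_i$ and $Y+c_iv_i$. With
$\theta=\tv(Y,Y+v_i)$, the laws of $Y$ and $Y+v_i$ can be written as
$(1-\theta)\nu+\theta\nu_0$ and $(1-\theta)\nu+\theta\nu_1$ for some
probability measures $\nu,\nu_0,\nu_1$. So $Y+c_iv_i$ can be generated by
tossing a coin, independent of $c_i$, that shows heads with probability
$\theta$, and then sampling from $\nu_{c_i}$ on heads and from $\nu$ on tails.
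Even if the coin is revealed, we learn nothing about $c_i$ on tails and at most
one bit on heads. Hence the mutual information is at most $\theta$.
\end{proof}

\section{Almost periods}
The aim of this section is the following lemma. For us it is essential that
the entropy rises by only $O(k)$, and that the exponent $5/3$ does not
exceed~$2$.
\begin{lemma}\label{periodlemma}
Let $k\geq1$ and $0<\epsilon<1$, and let $X$ be an integer-valued variable with
$\dd[X;X]\leq k$. Then there are an integer-valued variable $Z$ independent of
$X$ and a finite non-empty set $S\subset\Z$ such that every element of $S-S$ is
an $\epsilon$-period of $Y=X+Z$, and
\begin{equation*}
\HH(Y)\leq\HH(X)+O(k),\qquad \log\abs{S}\geq\HH(X)-O_\epsilon(k^{5/3}).
\end{equation*}
\end{lemma}
As in the work of Croot and Sisask~\cite{CS} and of Sanders~\cite{San10}, the
almost periods come from an intersection of many translates of a set. In terms
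of entropy, we take $n$ samples of $X$, reveal all their differences, and look
at what remains unknown. Each new sample might reveal $k$ bits, which is too
much. We shall smooth $X$ until $n$ samples reveal only $O(kn^{1/4})$ bits.

It is convenient to carry side information along. By a \emph{pair} we mean
jointly distributed variables $(Y,W)$ with $Y$ integer-valued. Let $(Y_i,W_i)$,
$i\geq0$, be independent copies of a pair. For a finite non-empty set $I$ of
indices, let $E_I$ be the list of all $W_i$ and all $Y_i-Y_j$ with $i,j\in I$.
Write $E_n$ for $E_{\{1,\dotsc,n\}}$. The \emph{profile} of the pair and its
\emph{slope} are
\begin{equation*}
a(n)=\HH(Y_1\mid E_n),\qquad b(n)=a(n)-a(n+1).
\end{equation*}
Thus $a(1)=\HH(Y\mid W)$, and $\HH(Y_i\mid E_I)=a(\abs{I})$ whenever $i\in I$.

If $I,J$ are disjoint, $i\in I$ and $j\in J$, then
\begin{equation}\label{identity}
\HH(Y_i-Y_j\mid E_I,E_J)=a(\abs{I})+a(\abs{J})-a(\abs{I}+\abs{J}).
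\end{equation}
Indeed, $\HH(Y_i,Y_j\mid E_I,E_J)=a(\abs{I})+a(\abs{J})$ by independence, and
$(E_I,E_J,Y_i-Y_j)$ carries the same information as $E_{I\cup J}$, so
\eqref{identity} is the chain rule. The same identity underlies Ar{\i}kan's
channel polarization~\cite{Ari}. For $I=\{0\}$ it reads
\begin{equation}\label{slope}
b(n)=\HH(Y_0-Y_1\mid W_0,E_n)-\HH(Y_0\mid W_0).
\end{equation}
This shows that $b$ is non-negative and non-increasing. In particular,
\begin{equation}\label{average}
b(m)\leq\frac{a(1)-a(m)}{m-1}\qquad\text{for }m\geq2.
\end{equation}

\begin{definition}
The \emph{$m$-smoothing} of $(Y,W)$ is the pair
$\bigl(Y_0-Y_1,\,(W_0,E_m)\bigr)$.
\end{definition}
\begin{lemma}\label{smoothlemma}
The profile $a^*$ of the $m$-smoothing satisfies $a^*(1)=a(1)+b(m)$ and
\begin{equation*}
a^*(n)\geq a(n)+a(nm)-a(nm+n)\qquad\text{for all }n\geq 1.
\end{equation*}
\end{lemma}
\begin{proof}
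The first assertion is \eqref{slope}. For the second, take pairwise disjoint
index sets $I=\{i_1,\dotsc,i_n\}$ and $J_1,\dotsc,J_n$ with $\abs{J_r}=m$. Pick
$j_r\in J_r$ and let $J=J_1\cup\dotsb\cup J_n$. Then
\begin{equation*}
(Y_r^*,W_r^*)=\bigl(Y_{i_r}-Y_{j_r},\,(W_{i_r},E_{J_r})\bigr),
\qquad r=1,\dotsc,n,
\end{equation*}
are independent copies of the $m$-smoothing. Every $W_r^*$ and every difference
$Y^*_r-Y^*_s=(Y_{i_r}-Y_{i_s})-(Y_{j_r}-Y_{j_s})$ is determined by $(E_I,E_J)$.
Therefore $a^*(n)\geq\HH(Y_{i_1}-Y_{j_1}\mid E_I,E_J)$, and \eqref{identity}
applies.
\end{proof}

So a steep slope at $nm$ forces the profile at $n$ to rise under smoothing.
The profile at $n$ cannot overtake the profile at $1$, which rises slowly.
This lets us pass from control at $m$ to control at $m^2$.
\begin{lemma}\label{squarelemma}
Let $m,h$ be integers with $1\leq h\leq(m-1)/2$, and suppose that
$a(1)-a(m)\leq g$. Then fewer than $h$ successive $m$-smoothings produce a pair
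whose profile $\tilde a$ satisfies
\begin{equation*}
\tilde a(1)\leq a(1)+\frac{2hg}{m-1},\qquad
\tilde a(1)-\tilde a(m^2)\leq\frac{3gm\log m}{h}.
\end{equation*}
\end{lemma}
\begin{proof}
Let $a_\tau$ and $b_\tau$ be the profile and the slope after $\tau$ smoothings,
and let $s=a_h(1)-a_0(m)$. The quantity $a_\tau(n)$ is non-increasing in $n$,
and by lemma~\ref{smoothlemma} it is non-decreasing in $\tau$. Hence all its
values with $0\leq\tau\leq h$ and $1\leq n\leq m$ lie in an interval of length
$s$. By \eqref{average}, $b_\tau(m)\leq s/(m-1)$ for these $\tau$. Thus
\begin{equation*}
s=a_0(1)-a_0(m)+\sum_{\tau=0}^{h-1}b_\tau(m)\leq g+s/2,
\end{equation*}
and so $s\leq 2g$. It follows that $a_\tau(1)\leq a(1)+2hg/(m-1)$ for every
$\tau\leq h$.

Let $1\leq n<m$. Since $b_\tau$ is non-increasing, lemma~\ref{smoothlemma}
gives
\begin{align*}
a_\tau(nm)-a_\tau(nm+m)&\leq\frac mn\bigl(a_\tau(nm)-a_\tau(nm+n)\bigr)\\
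&\leq\frac mn\bigl(a_{\tau+1}(n)-a_\tau(n)\bigr).
\end{align*}
We sum over $n$ and $\tau$. The left side telescopes in $n$ and the right side
in $\tau$, so
\begin{equation*}
\sum_{\tau=0}^{h-1}\bigl(a_\tau(m)-a_\tau(m^2)\bigr)\leq
sm\sum_{n=1}^{m-1}\frac1n\leq 2gm\log m.
\end{equation*}
Some $\tau<h$ therefore has $a_\tau(m)-a_\tau(m^2)\leq (2gm\log m)/h$. Since
also $a_\tau(1)-a_\tau(m)\leq 2g\leq (gm\log m)/h$, we can take
$\tilde a=a_\tau$.
\end{proof}

\begin{proof}[Proof of lemma~\ref{periodlemma}]
Put
\begin{equation*}
\kappa=2^{60}k,\qquad g(m)=\frac{\kappa m^{1/4}}{\log^2m},\qquad
m_j=2^{2^j}\quad(j\geq6).
\end{equation*}
Begin with the pair $(X,W)$ in which $W$ is constant. It has $a(1)=\HH(X)$ and
$b(1)=\dd[X;X]\leq k$, whence $a(1)-a(m_6)\leq 2^{64}k=g(m_6)$.

Suppose we have a pair with $a(1)-a(m)\leq g(m)$ for $m=m_j$. The integer
$h=12m^{3/4}\log m$ is at most $(m-1)/2$, because $m\geq2^{64}$. By
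lemma~\ref{squarelemma} we obtain a pair with
\begin{equation*}
\tilde a(1)-\tilde a(m^2)\leq \tfrac14m^{1/4}g(m)=g(m^2),\qquad
\tilde a(1)-a(1)\leq\frac{25\kappa}{\log m}=\frac{25\kappa}{2^j}.
\end{equation*}
As $\sum_{j\geq6}25/2^j<1$, for each $m\in\{m_6,m_7,\dotsc\}$ some sequence of
smoothings leads to a pair with
\begin{equation}\label{goodpair}
a(1)\leq\HH(X)+\kappa,\qquad a(1)-a(m)\leq g(m),\qquad
b(m)\leq\kappa m^{-3/4}.
\end{equation}
The last inequality here comes from \eqref{average}. Let $\eta=\epsilon^2/32$,
and let $m$ be the least $m_j$ with $\kappa m_j^{-3/4}\leq\eta$. Then
$m\leq(\kappa/\eta)^{8/3}$, and so $g(m)=O_\epsilon(k^{5/3})$. Fix a pair
satisfying \eqref{goodpair} for this~$m$.

Next we remove the side information. Our pair has the form $(X+Z,W)$ with $X$
independent of $(Z,W)$, since the initial pair has this form and smoothing
preserves it. Take independent copies of the pair, condition on a value of
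$(W_0,E_m)$, and denote the conditioned variables $Y_0$ and $Y_1$ by $Y$ and
$T$. They are independent, and $Y$ is the sum of a copy of $X$ and an
independent variable. So the three quantities
\begin{equation*}
\HH(Y)-\HH(X),\qquad \HH(Y-T)-\HH(Y),\qquad \HH(Y-T)-\HH(T)
\end{equation*}
are non-negative. By \eqref{slope} and \eqref{goodpair} their averages over the
value of $(W_0,E_m)$ are at most $\kappa$, $\eta$ and $g(m)+\eta$ respectively.
By Markov's inequality we can fix a value for which they are at most $4\kappa$,
$4\eta$ and $4(g(m)+\eta)$.

The set $S$ is now extracted as in \cite[Section~4]{Rag}. In terms of the
Kullback--Leibler divergence,
\begin{equation*}
\sum_x\Pr(T=x)\,\mathrm{D}(Y-x\,\Vert\,Y-T)=\HH(Y-T)-\HH(Y)\leq\epsilon^2/8.
\end{equation*}
Let $S$ consist of those $x$ in the support of $T$ for which the divergence is
at most $\epsilon^2/4$. Then $p=\Pr(T\in S)\geq1/2$. Pinsker's inequality gives
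$\tv(Y-x,Y-T)\leq\epsilon/2$ for $x\in S$, so all elements of $S-S$ are
$\epsilon$-periods of $Y$. Conditioning on whether $T\in S$, we find
\begin{align*}
\HH(T)&\leq 1+p\log\abs{S}+(1-p)\HH(T\mid T\notin S),\\
\HH(Y-T)&\geq p\HH(Y)+(1-p)\HH(T\mid T\notin S),
\end{align*}
where the last terms are absent if $p=1$. Hence
$p\bigl(\HH(Y)-\log\abs{S}\bigr)\leq 1+4(g(m)+\eta)$. Since
$\HH(Y)\geq\HH(X)$, the bound on $\abs{S}$ follows.
\end{proof}

\section{Small doubling in groups with $2$-torsion}
We measure how far $X$ is from being invariant under a finite subgroup $V$ by
\begin{equation}\label{deficiency}
\delta_V(X)=\HH(X+U_V)-\HH(X)=\log\abs{V}+\HH(\pi_VX)-\HH(X).
\end{equation}
This is non-negative and equals $\log\abs{V}-\HH(X\mid\pi_VX)$. For
$V\subset V_1$ we have
\begin{equation}\label{additive}
\delta_{V_1}(X)=\delta_V(X)+\delta_{V_1/V}(\pi_VX).
\end{equation}

Green, Manners and Tao~\cite{GMT} showed that theorem~\ref{pfr} implies that a
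set of small doubling in $\Z^r$ has a large subset of low dimension. They did
this by repeatedly reducing modulo~$2$. The argument in this section is dual to
theirs. We work with the kernel of multiplication by $2$ in place of its
cokernel, and conclude that $X$ is roughly invariant under a subgroup whose
quotient has few generators.

\begin{lemma}\label{ranklemma}
Let $X$ take values in an abelian group $G$, and let $V\cong\F_2^r$ be a
subgroup of $G$. Suppose that $\delta_{V_1}(X)>48\,\dd_{V_1}(X)$ for every
non-zero subgroup $V_1$ of $V$. Then $r\leq3\delta_V(X)$.
\end{lemma}
\begin{proof}
We use induction on $r$, the case $r=0$ being trivial. Let $r\geq1$. Put
$\Delta=\delta_V(X)$ and $\gamma=\dd_V(X)$, so that $0\leq\gamma<\Delta/48$.
Translate each fiber $X_y=(X\mid\pi_VX=y)$ so that it takes values in $V$.
Choose $y_0$ with $\E_y\dd[X_y;X_{y_0}]\leq\gamma$. By the triangle inequality
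$\dd[X_{y_0};X_{y_0}]\leq2\gamma$, so theorem~\ref{pfr} yields a subgroup
$V_1\subset V$ with $\dd[X_{y_0};U_{V_1}]\leq11\gamma$. Thus
$\E_y\dd[X_y;U_{V_1}]\leq12\gamma<\Delta/4$.

It follows from \eqref{deficiency} that
$2\,\dd[X_y;U_{V_1}]=\delta_{V_1}(X_y)+\HH(\pi_{V_1}X_y)$. Moreover
$\E_y\delta_{V_1}(X_y)=\delta_{V_1}(X)$, because $\pi_{V_1}X$ determines
$\pi_VX$. Therefore
\begin{equation*}
\delta_{V_1}(X)<\Delta/2\qquad\text{and}\qquad
\E_y\HH(\pi_{V_1}X_y)<\Delta/2.
\end{equation*}
The first inequality shows that $V_1\neq V$, and then by induction
$\log\abs{V_1}\leq 3\Delta/2$. The second gives
\begin{equation*}
r-\Delta=\E_y\HH(X_y)\leq\log\abs{V_1}+\E_y\HH(\pi_{V_1}X_y)\leq2\Delta.
\qedhere
\end{equation*}
\end{proof}

In the next lemma $F$ is identified with the subgroup $\{0\}\times F$ of
$\Z\times F$.
\begin{lemma}\label{subgrouplemma}
Let $q$ be a power of $2$ and $F=(\Z/q\Z)^N$. Let $X$ be a variable with values
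in $\Z\times F$ whose second coordinate is uniform on $F$, and let
$D=\dd[X;X]$. Then $F$ has a subgroup $V$ with
\begin{equation*}
\delta_V(X)\leq48D\qquad\text{and}\qquad\abs{F/V}\leq q^{9D}.
\end{equation*}
\end{lemma}
\begin{proof}
Let $V$ be maximal among the subgroups of $F$ that satisfy
\begin{equation}\label{maximal}
\delta_V(X)\leq48\bigl(D-\dd[\pi_VX;\pi_VX]\bigr).
\end{equation}
The zero subgroup is one of them. Write $\bar X=\pi_VX$ and $\bar F=F/V$. Then
$\delta_V(X)\leq48D$ and $\dd[\bar X;\bar X]\leq D$.

Every non-zero subgroup $V_1/V$ of $\bar F$ has
$\delta_{V_1/V}(\bar X)>48\,\dd_{V_1/V}(\bar X)$. For otherwise
lemma~\ref{fibring} would give
\begin{equation*}
\delta_{V_1/V}(\bar X)\leq
48\bigl(\dd[\bar X;\bar X]-\dd[\pi_{V_1}X;\pi_{V_1}X]\bigr),
\end{equation*}
and by \eqref{additive} the larger group $V_1$ would satisfy \eqref{maximal}.

Write $\bar F$ as a direct sum of $r$ non-trivial cyclic groups. Their orders
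divide $q$, so it suffices to show that $r\leq9D$. The kernel $Q$ of
multiplication by $2$ on $\Z\times\bar F$ is a subgroup of $\bar F$ isomorphic
to $\F_2^r$. By lemma~\ref{ranklemma} and \eqref{deficiency},
\begin{equation}\label{rankbound}
r\leq3\delta_Q(\bar X)=3\bigl(r+\HH(2\bar X)-\HH(\bar X)\bigr).
\end{equation}
Let $\rho\colon\Z\times\bar F\to\bar F/2\bar F$ be the natural map. The variable
$\rho(\bar X'-2\bar X)=\rho(\bar X')$ is uniform on a group of order $2^r$.
Hence
\begin{equation*}
\HH(\bar X'-2\bar X)=r+\HH\bigl(\bar X'-2\bar X\mid\rho(\bar X')\bigr)
\geq r+\HH(2\bar X).
\end{equation*}
By lemma~\ref{dilate} the left side is at most $\HH(\bar X)+3D$. So the right
side of \eqref{rankbound} is at most $9D$.
\end{proof}

\section{Long progressions and collinear points}
To bring lemma~\ref{subgrouplemma} to bear on the integers we have to create
torsion. If $v_1,\dotsc,v_N$ are almost periods divisible by $q$, then
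$u\mapsto\sum u_iv_i/q$ is a homomorphism from $(\Z/q\Z)^N$ to $\Z$ except for
carries, and the carries are almost periods. Adding its graph to $Y$ thus has
little effect on the doubling. A short vector in the subgroup given by
lemma~\ref{subgrouplemma} will provide the common difference of the
progression.

\begin{proof}[Proof of theorem~\ref{apthm}]
Let $k=\log K\geq1$ and let $X$ be uniform on $A$. Then $\HH(X)=\log\abs{A}$
and $\dd[X;X]\leq k$. Take $Y=X+Z$ and $S$ from lemma~\ref{periodlemma} with
$\epsilon=1/36$. Two applications of \eqref{KV} give
\begin{equation*}
\HH(Y-Y')\leq\HH(X-X')+2\bigl(\HH(Y)-\HH(X)\bigr),
\end{equation*}
so $\dd[Y;Y]=O(k)$. Put $N=\lfloor36\,\dd[Y;Y]\rfloor+1=O(k)$.

Let $C_0$ be a large absolute constant. If $\log\abs{A}\leq C_0k^2$, then
$\abs{A}^{1/k}\leq K^{C_0}$, and any progression of length
$\lceil\abs{A}^{1/k}\rceil$ that meets $A$ will do. So assume that
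$\log\abs{A}>C_0k^2$. If $C_0$ is large enough, then
$\log\abs{S}\geq\frac12\log\abs{A}\geq4(N+2)$. Let $L$ be the largest power of
$2$ with $(2L)^{N+2}\leq\abs{S}$. Then
\begin{equation}\label{length}
\log L>\frac{\log\abs{S}}{N+2}-2\geq\frac{\log\abs{A}}{4(N+2)}
\geq\frac{c\log\abs{A}}{k}
\end{equation}
for an absolute constant $0<c\leq1$.

Put $q=L^2$. Some residue class modulo $q$ contains at least $(2L)^N$ elements
of $S$. Hence at least $(2L)^N$ multiples of $q$ are $\epsilon$-periods of $Y$.
Among them we choose $v_1,\dotsc,v_N$ such that
\begin{equation}\label{independent}
z_1v_1+\dotsb+z_Nv_N\neq0\quad\text{for all non-zero $z\in\Z^N$ with
$\max_i\abs{z_i}<L$}.
\end{equation}
This can be done one element at a time, since the vectors $(z_1,\dotsc,z_j)$
with $z_j\neq0$ exclude fewer than $(2L)^j$ values of $v_j$.

Let $F=(\Z/q\Z)^N$. For $u\in F$ let $u_i\in\{0,\dotsc,q-1\}$ represent the
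$i$-th coordinate, and define the integer $f(u)=\sum_iu_iv_i/q$. Let $U$ be
uniform on $F$ and independent of $Y$, and set
\begin{equation*}
\tilde Y=\bigl(Y+f(U),\,U\bigr)\in\Z\times F,\qquad D=\dd[\tilde Y;\tilde Y].
\end{equation*}
Note that $\HH(\tilde Y)=\HH(Y)+\log\abs{F}$.

\begin{claim}\label{firstclaim}
$D<N/18$.
\end{claim}
\begin{claim}\label{secondclaim}
Let $J$ be uniform on $\{0,\dotsc,L-1\}$ and independent of $(X,Z,U)$. There is
an integer $v\neq0$ with $\HH(Y-Jv)\leq\HH(Y)+4N$.
\end{claim}

\begin{proof}[Proof of claim~\ref{firstclaim}]
The second coordinate $U-U'$ of $\tilde Y-\tilde Y'$ is uniform on $F$.
Condition on $U-U'=w$. Then $U_i-U_i'=w_i-qc_i$ with $c_i\in\{0,1\}$. The
conditioning acts on each coordinate separately, so $Y,Y',c_1,\dotsc,c_N$ are
independent. The first coordinate of $\tilde Y-\tilde Y'$ is
$Y-Y'+f(w)-\sum_ic_iv_i$. By lemma~\ref{carry} its entropy is at most
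$\HH(Y-Y')+N/36$. Averaging over $w$ we obtain
\begin{equation*}
\HH(\tilde Y-\tilde Y')\leq\log\abs{F}+\HH(Y-Y')+N/36,
\end{equation*}
that is, $D\leq\dd[Y;Y]+N/36<N/18$.
\end{proof}

\begin{proof}[Proof of claim~\ref{secondclaim}]
Lemma~\ref{subgrouplemma} gives a subgroup $V$ of $F$ with
$\delta_V(\tilde Y)\leq48D$ and $\abs{F/V}\leq L^{18D}<L^N$. Two of the $L^N$
vectors in $\{0,\dotsc,L-1\}^N$ have the same image in $F/V$. Their difference
$z$ is a non-zero integer vector with $\abs{z_i}<L$ whose reduction modulo $q$
lies in $V$. By \eqref{independent} the integer $v=\sum_iz_iv_i/q$ is non-zero.

Let $U^*=U+Jz\in F$. It is uniform on $F$ and independent of $(Y,J)$. Since
$Jz$ takes values in $V$,
\begin{equation*}
\HH\bigl(Y+f(U),U^*\bigr)=\HH\bigl(\tilde Y+(0,Jz)\bigr)\leq
\HH(\tilde Y+U_V)\leq\HH(\tilde Y)+48D.
\end{equation*}
Subtracting $\log\abs{F}$ gives $\HH(Y+f(U)\mid U^*)\leq\HH(Y)+48D$.

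As $\abs{Jz_i}<q$, we have $U_i=U_i^*-Jz_i+qe_i$, where $e_i\in\{0,1\}$ if
$z_i\geq0$ and $e_i\in\{0,-1\}$ if $z_i<0$. So $e=(e_1,\dotsc,e_N)$ takes at
most $2^N$ values, and
\begin{equation*}
Y+f(U)=Y-Jv+f(U^*)+\sum_ie_iv_i.
\end{equation*}
Thus $Y-Jv$ is determined by $Y+f(U)$, $U^*$ and $e$. Consequently
\begin{equation*}
\HH(Y-Jv)=\HH(Y-Jv\mid U^*)\leq\HH(Y)+48D+N\leq\HH(Y)+4N.\qedhere
\end{equation*}
\end{proof}

By claim~\ref{secondclaim}, $\HH(X-Jv)\leq\HH(Y-Jv)\leq\HH(X)+O(k)$. Therefore
\begin{equation*}
\HH(J\mid X-Jv)=\HH(J)+\HH(X)-\HH(X-Jv)\geq\log L-O(k).
\end{equation*}
So there is an $x$ such that $J$ takes at least $K^{-O(1)}L$ values on the
event $X-Jv=x$. For each of these values $j$ we have $x+jv\in A$. In view of
\eqref{length}, the progression $P=\{x+jv:0\leq j<L\}$ is as required.
\end{proof}

We now return to point sets.
\begin{lemma}\label{linelemma}
Let $c,C$ be as in theorem~\ref{apthm}. If $K\geq2$ and $A\subset\R^d$ is a
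finite non-empty set with $\abs{A-A}\leq K\abs{A}$, then some line contains at
least $K^{-C}\abs{A}^{c/\log K}$ points of $A$.
\end{lemma}
\begin{proof}
Let $M=K^C\abs{A}$. Consider the non-zero elements of $A-A$, together with all
vectors $i(a_2-a_1)-j(a_3-a_1)$ in which $a_1,a_2,a_3\in A$ are not collinear
and $i,j$ are integers with $0<\abs{i},\abs{j}\leq M$. These are finitely many
non-zero elements of the subgroup of $\R^d$ generated by $A$. That subgroup is
free abelian of finite rank, so it has a homomorphism $\psi$ to $\Z$ that
vanishes on none of them.

The set $\psi(A)$ has $\abs{A}$ elements and at most $K\abs{A}$ differences.
Let $P=\{x+jv:0\leq j<\abs{P}\}$ be the progression that theorem~\ref{apthm}
provides for it. Then $\abs{P}\leq K^C\abs{\psi(A)\cap P}\leq M$. If
$a_1,a_2,a_3\in A$ are distinct and $\psi(a_r)=x+j_rv\in P$ for $r=1,2,3$, then
$\psi$ vanishes on $(j_3-j_1)(a_2-a_1)-(j_2-j_1)(a_3-a_1)$, so $a_1,a_2,a_3$
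are collinear. Hence all points of $A$ that are mapped into $P$ lie on one
line.
\end{proof}

\begin{proof}[Proof of theorems~\ref{mainthm} and~\ref{generalthm}]
Let $A,B\subset\R^d$ have $n\geq2$ elements each, and suppose that no line
contains more than $t$ points of $A$. Put $K=(\abs{A+B}/n)^2$. Since
$\abs{A+B}\geq2n-1$, we have $K>2$. Ruzsa's triangle inequality
$\abs{A-A}\abs{B}\leq\abs{A+B}^2$ (see \cite[Chapter~2]{TV}) gives
$\abs{A-A}\leq Kn$. By lemma~\ref{linelemma},
\begin{equation*}
C\log K+\log t\geq\frac{c\log n}{\log K}.
\end{equation*}
One of the terms on the left is at least half of the right side, whence
\begin{equation*}
2\log\frac{\abs{A+B}}{n}=\log K\geq
\min\left(\sqrt{\frac{c\log n}{2C}},\ \frac{c\log n}{2\log t}\right).
\end{equation*}
For $t=2$ this is the lower bound in theorem~\ref{mainthm}, and for $B=A$ it is
the lower bound in theorem~\ref{generalthm}.

For the upper bounds we may work in any dimension. Indeed, a generic linear map
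to $\R^2$ is injective on a given finite set, creates no new collinear triples
in it, and does not enlarge its sumset.

The first example is Behrend's sphere~\cite{Beh}, as used
in~\cite{EFPR,Pach,Stan}. Let $s=\lceil\sqrt{\log n}\rceil$, $d=s+2$ and
$L=2^{s+2}$. The function $x_1^2+\dotsb+x_d^2$ takes at most $dL^2$ values on
$\{1,\dotsc,L\}^d$, so some sphere contains at least
$L^{d-2}/d\geq2^{s^2}\geq n$ points of this grid. Let $A$ consist of $n$ of
them. No three are collinear, and $\abs{A+A}\leq(2L)^d=2^{s^2+5s+6}$. As
$n>2^{(s-1)^2}$, we get $\log\sigma(n,t)\leq7s+5$. This also proves
\eqref{upper}.

For the second example let $d=\lceil\log n/\log t\rceil$ and
$r=\lceil n/t^{d-1}\rceil\leq t$. The box
$\{1,\dotsc,t\}^{d-1}\times\{1,\dotsc,r\}$ has between $n$ and $2n$ points, and
at most $t$ of them lie on a line. Any $n$-element subset $A$ of it has
$\abs{A+A}\leq2^{d+1}n$. Thus $\log\sigma(n,t)\leq d+1\leq3\log n/\log t$.
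\end{proof}

\begin{proof}[Proof of corollary~\ref{cor}]
Let $A$ be a set of $n$ points with no three on a line, and let $R$ be the
number of solutions to $a_1+a_2=a_3+a_4$ in $A$. Then $A$ spans $R/8+O(n^2)$
parallelograms. Put $K=\max(2,n^3/R)$. By the Balog--Szemer\'edi--Gowers
theorem \cite[Section~2.5]{TV} there is a set $A_1\subset A$ with
$\abs{A_1}\geq K^{-C_1}n$ and $\abs{A_1-A_1}\leq K^{C_1}\abs{A_1}$, where $C_1$
is absolute. Either $K^{C_1}\geq\sqrt n$, or $\abs{A_1}\geq\sqrt n$ and
theorem~\ref{mainthm} gives $K^{C_1}\geq2^{c\sqrt{(\log n)/2}}$. In both cases
$R\leq n^32^{-\Omega(\sqrt{\log n})}$ for large $n$. In the other direction,
$R\geq n^4/\abs{A+A}$ by the Cauchy--Schwarz inequality, so the first example
above has $R\geq n^32^{-O(\sqrt{\log n})}$.

Now let $A$ be a set of $n\geq2$ squares, and put $K=(\abs{A+A}/n)^2>2$. As
before $\abs{A-A}\leq Kn$. Bombieri, Granville and Pintz~\cite{BGP} proved that
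an arithmetic progression of $L$ integers contains at most $L^{2/3+o(1)}$
squares, uniformly over all progressions. For the progression $P$ of
theorem~\ref{apthm} this gives $K^{-C}\abs{P}=O(\abs{P}^{3/4})$. Hence
$n^{c/\log K}\leq\abs{P}\leq K^{O(1)}$, that is,
$\log K=\Omega(\sqrt{\log n})$.
\end{proof}

The constant that our proof gives in theorem~\ref{mainthm} is far smaller than
the one in the sphere construction, and we do not know whether the exponent has
an asymptotic formula.
\begin{question}
Does $\log(\mu(n)/n)/\sqrt{\log n}$ converge as $n\to\infty$? If so, what is
the limit?
\end{question}

\begin{thebibliography}{GGMT25}

\bibitem[Ar{\i}09]{Ari}
Erdal Ar{\i}kan.
\newblock Channel polarization: a method for constructing capacity-achieving
  codes for symmetric binary-input memoryless channels.
\newblock {\em IEEE Trans. Inform. Theory}, 55(7):3051--3073, 2009.

\bibitem[Beh46]{Beh}
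F.~A. Behrend.
\newblock On sets of integers which contain no three terms in arithmetical
  progression.
\newblock {\em Proc. Nat. Acad. Sci. U.S.A.}, 32:331--332, 1946.

\bibitem[BGP92]{BGP}
Enrico Bombieri, Andrew Granville, and J\'anos Pintz.
\newblock Squares in arithmetic progressions.
\newblock {\em Duke Math. J.}, 66(3):369--385, 1992.

\bibitem[Buk08]{Bukh}
Boris Bukh.
\newblock Sums of dilates.
\newblock {\em Combin. Probab. Comput.}, 17(5):627--639, 2008.

\bibitem[Cha04]{Chang}
Mei-Chu Chang.
\newblock On problems of Erd\H{o}s and Rudin.
\newblock {\em J. Funct. Anal.}, 207(2):444--460, 2004.

\bibitem[CS10]{CS}
Ernie Croot and Olof Sisask.
\newblock A probabilistic technique for finding almost-periods of convolutions.
\newblock {\em Geom. Funct. Anal.}, 20(6):1367--1396, 2010.

\bibitem[EFF91]{EFF}
Paul Erd\H{o}s, Peter Fishburn, and Zolt\'an F\"uredi.
\newblock Midpoints of diagonals of convex $n$-gons.
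\newblock {\em SIAM J. Discrete Math.}, 4(3):329--341, 1991.

\bibitem[EFPR93]{EFPR}
Paul Erd\H{o}s, Zolt\'an F\"uredi, J\'anos Pach, and Imre~Z. Ruzsa.
\newblock The grid revisited.
\newblock {\em Discrete Math.}, 111:189--196, 1993.

\bibitem[GGMT25]{GGMT}
W.~T. Gowers, Ben Green, Freddie Manners, and Terence Tao.
\newblock On a conjecture of Marton.
\newblock {\em Ann. of Math. (2)}, 201(2):515--549, 2025.
\newblock arXiv:2311.05762.

\bibitem[GMT25]{GMT}
Ben Green, Freddie Manners, and Terence Tao.
\newblock Sumsets and entropy revisited.
\newblock {\em Random Structures Algorithms}, 66(1):e21252, 2025.

\bibitem[Mat09]{Mat}
Ji\v{r}\'{\i} Matou\v{s}ek.
\newblock Blocking visibility for points in general position.
\newblock {\em Discrete Comput. Geom.}, 42(2):219--223, 2009.

\bibitem[Pac03]{Pach}
J\'anos Pach.
\newblock Midpoints of segments induced by a point set.
\newblock {\em Geombinatorics}, 13(2):98--105, 2003.

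\bibitem[PW10]{PW}
Attila P\'or and David~R. Wood.
\newblock On visibility and blockers.
\newblock {\em J. Comput. Geom.}, 1(1):29--40, 2010.
\newblock arXiv:0912.1150.

\bibitem[Rag25]{Rag}
Rushil Raghavan.
\newblock Improved bounds for the Freiman--Ruzsa theorem.
\newblock arXiv:2512.11217, revised version.

\bibitem[San09]{San09}
Tom Sanders.
\newblock Three-term arithmetic progressions and sumsets.
\newblock {\em Proc. Edinb. Math. Soc. (2)}, 52(1):211--233, 2009.

\bibitem[San10]{San10}
Tom Sanders.
\newblock On a nonabelian Balog--Szemer\'edi-type lemma.
\newblock {\em J. Aust. Math. Soc.}, 89(1):127--132, 2010.

\bibitem[Sta02]{Stan}
Yonutz~V. Stanchescu.
\newblock Planar sets containing no three collinear points and non-averaging
  sets of integers.
\newblock {\em Discrete Math.}, 256:387--395, 2002.

\bibitem[TV06]{TV}
Terence Tao and Van Vu.
\newblock {\em Additive combinatorics}.
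\newblock Cambridge University Press, 2006.

\end{thebibliography}

\end{document}
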